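\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\title[Gyroscopic stabilization is not robust]{Gyroscopic stabilization is not robust in three or more degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider equilibria of natural mechanical systems with gyroscopic forces at which the potential does not have a nondegenerate minimum. Such an equilibrium can be linearly stable. With two degrees of freedom it can be Lyapunov stable for an open set of potentials. We prove that this never happens with three or more degrees of freedom: for any smooth kinetic energy and any closed gyroscopic form, an arbitrarily $C^\infty$-small change of the potential alone makes the equilibrium unstable. This settles the smooth density version of Arnold's instability conjecture within the class of mechanical systems. In the elliptic case we obtain a trajectory that accumulates at the equilibrium. The result applies to steady motions, to the spatial triangular libration points, and to Hamiltonizable gyroscopic Chaplygin systems.
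\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Equilibria of mechanical systems with gyroscopic forces}
The aim of this paper is to determine which equilibria of a system with gyroscopic forces remain Lyapunov stable under all small changes of the potential.

Let $Q$ be an $n$-dimensional manifold with a Riemannian metric $\mathbf G$, a closed two-form $\mathbf F$ and a potential $V$, all of class $C^\infty$. Locally $\mathbf F=d\mathbf A$, and the motion is governed by the Hamiltonian
\begin{equation}\label{H}
H(q,p)=\tfrac12|p-\mathbf A(q)|^2_{\mathbf G}+V(q).
\end{equation}
Let $q=0$ be a critical point of $V$. We choose coordinates and a gauge in which $\mathbf G(0)$ is the identity, $\mathbf A(0)=0$ and $V(0)=0$. The linearized equations are
\begin{equation}\label{lin}
\ddot q=B\dot q-Cq,\qquad B^T=-B,\qquad C=V''(0).
\end{equation}
The equilibrium is called \emph{elliptic} if the $2n$ eigenvalues of \eqref{lin} are distinct and purely imaginary.

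If $C$ is positive definite, the equilibrium is stable by the Lagrange--Dirichlet theorem. Without gyroscopic forces, the converse is a problem about degenerate critical points (see \cite{Y} for analytic potentials). With gyroscopic forces there are instability criteria under additional hypotheses (see \cite{BN,Bu}). However, as Thomson and Tait \cite{TT} observed, a saddle or a maximum of even index can be elliptic. This is \emph{gyroscopic stabilization}. For $n=2$, the Arnold--Moser theorem then gives Lyapunov stability under an open condition on the $4$-jet of $H$ (see \cite{AKN}).

\begin{dfn}
Fix a small closed ball around $q=0$. A function $W\in C^\infty(Q)$ is \emph{admissible} if it is supported in this ball, $W(0)=0$ and $dW(0)=0$. The equilibrium is \emph{robustly stable} if it is Lyapunov stable for the potential $V+W$, for all admissible $W$ in some $C^\infty$-neighborhood of zero.
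\end{dfn}

For $n\ge3$, Arnold \cite[Section 1.8]{A94} conjectured that an elliptic equilibrium of a generic analytic Hamiltonian is unstable when the quadratic part is indefinite. In the smooth category, Douady and Le Calvez \cite{DL} and Douady \cite{D} constructed unstable elliptic points. In \cite{D} the Birkhoff normal form is an arbitrary nondegenerate one. Kaloshin, Mather and Valdinoci \cite{KMV} deduced generic instability of convex resonant elliptic points of four-dimensional maps from results announced by Mather. Fayad \cite{F} found the first nonresonant analytic examples, and density results were recently obtained by Fayad, Paradela, Saprykina and Seara \cite{FPSS}.

These results concern general Hamiltonians or symplectic maps. To our knowledge, they leave open whether gyroscopic stabilization can be robust within the class \eqref{H}. Diffusion is known for generic perturbations of the potential in a priori unstable systems (see \cite{CL}), but such results do not reach an elliptic equilibrium, where all hyperbolicity vanishes.

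\subsection{Results and outline}
Our main result is the following converse of the Lagrange--Dirichlet theorem.

\begin{thm}\label{main}
Let $n\ge3$ and let $\mathbf G$ and $\mathbf F$ be arbitrary. An equilibrium of the system \eqref{H} is robustly stable if and only if it is a nondegenerate local minimum of $V$.
\end{thm}

The essential case is the elliptic one, where we prove more.

\begin{thm}\label{ell}
Let $n\ge3$. Assume that the equilibrium is elliptic and that $C$ is not positive definite. There are arbitrarily $C^\infty$-small admissible functions $W$ such that, for the potential $V+W$, the equilibrium is still elliptic and belongs to the $\alpha$-limit set of a nonconstant trajectory. In particular, it is Lyapunov unstable.
\end{thm}

These are density statements in the smooth category. Near the origin, $W$ is the sum of a polynomial and a flat function. We do not claim genericity, or a result for analytic perturbations.

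We use Arnold's chains of whiskered tori \cite{A64}. The idea of producing a chain that accumulates at the equilibrium by flat perturbations supported away from the tori comes from \cite{DL,D}. A resonance issuing from the fixed point was used in \cite{KMV}.

Two difficulties are specific to potentials. A potential cannot in general cancel the remainder of the normal form, so we cannot start from an integrable system. It also cannot be localized in the phase space, and the projections to $Q$ of tori of different sizes overlap. The main new point is the construction of an open cone in $Q$ that is crossed by the separatrices and avoided by \emph{all} the tori of the chain.

In Section \ref{sec2} we describe the action of polynomial potentials on the normal form. The resonance and the cone are chosen in Section \ref{sec3} (Proposition \ref{prep}). Section \ref{sec4} provides the whiskered tori (Proposition \ref{tori}). In Section \ref{sec5} we connect them by placing small bumps of the potential along a ray in the cone (Proposition \ref{het}), and we complete the proofs. Applications are given in Section \ref{sec6}.

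\section{Normal modes and polynomial potentials}\label{sec2}

Throughout, polynomial perturbations of $V$ are multiplied by a fixed cut-off function equal to $1$ near the origin. The bracket $\la\cdot,\cdot\ra$ denotes the standard bilinear pairing.

\subsection{Modes in general position}
The eigenvalues of \eqref{lin} are the roots of $\det(\lambda^2-\lambda B+C)$. By transposition, they come in pairs $\pm\lambda$. The \emph{mode} of a simple eigenvalue is a nonzero vector in the kernel of $\lambda^2-\lambda B+C$. Consider the open condition

\begin{itemize}
\item[(G)] the eigenvalues are simple, and the modes of any $n$ eigenvalues, no two of which are opposite, form a basis of $\C^n$.
\end{itemize}

\begin{lem}\label{gen}
For every $B$, condition {\rm(G)} holds for a dense set of real symmetric matrices $C$.
\end{lem}

\begin{proof}
The complex symmetric matrices that violate (G) form a constructible set. Such a set is either dense or contained in a proper algebraic subset. Since (G) is open, it suffices to find one matrix that satisfies it.

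Take $C=t^2D$, where $D$ is diagonal with distinct positive entries, and set $\lambda=t\lambda'$. As $t\to\infty$, the pencil $\lambda'^2-\lambda'B/t+D$ tends to $\lambda'^2+D$. Hence for large $t$ the eigenvalues are simple, and both modes of the $j$-th pair are close to the $j$-th coordinate axis.
\end{proof}

Until the end of the proof of Theorem \ref{ell} we assume that the equilibrium is elliptic, that (G) holds, and that $C$ has a negative eigenvalue. These assumptions persist under small perturbations. There are linear canonical coordinates $z_j=\sqrt{I_j}\,e^{i\theta_j}$ in which the quadratic part of $H$ and the position are
\begin{equation}\label{q}
H_2=\la\omega,I\ra,\qquad q(I,\theta)=\sum_{j=1}^n\sqrt{I_j}\,\big(a_je^{i\theta_j}+\bar a_je^{-i\theta_j}\big).
\end{equation}
Here $a_j$ and $\bar a_j$ are the modes of $\pm i\omega_j\neq0$. Since $H_2=\frac12|\dot q|^2+\frac12\la Cq,q\ra$ is indefinite, the $\omega_j$ take both signs. Set
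\[
\ell_j(\xi)=\la\xi,a_j\ra,\qquad \bar\ell_j(\xi)=\la\xi,\bar a_j\ra.
\]
For $k\in\Z^n$ we write $I^{|k|/2}=\prod_j I_j^{|k_j|/2}$.

\subsection{Fourier coefficients of a potential}

\begin{prop}\label{alg}
\begin{itemize}
\item[(i)] If all $I_j>0$, the map $q(I,\cdot)\colon\T^n\to\R^n$ has finite fibers.
\item[(ii)] Every real homogeneous polynomial of degree $d$ in $I$ is the average over $\theta$ of $W(q(I,\theta))$, for some real homogeneous polynomial $W$ of degree $2d$.
\item[(iii)] Let $k\in\Z^n$ have nonzero components and let $m=\sum|k_j|$. As $W$ runs over the real homogeneous polynomials of degree $m$, the coefficient of $I^{|k|/2}e^{i\la k,\theta\ra}$ in $W(q(I,\theta))$ takes all complex values.
\end{itemize}
\end{prop}

\begin{proof}
(i) Replace $e^{i\theta_j}$ by $\zeta_j\in\C^*$. Put $(b_j,t_j)=(a_j,\zeta_j)$ if $|\zeta_j|\ge1$, and $(b_j,t_j)=(\bar a_j,\zeta_j^{-1})$ otherwise. Then $q-\sum\sqrt{I_j}\,t_jb_j$ is bounded. By (G), the $t_j$ are bounded on each fiber. So the fibers are compact algebraic subsets of $(\C^*)^n$, and therefore finite.

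(ii) Let $\sigma_j=\ell_j\bar\ell_j$. For $\xi\in\R^n$, the average of $\la\xi,q\ra^{2d}$ is
\[
\sum_{|\alpha|=d}\frac{(2d)!}{(\alpha!)^2}\,\sigma(\xi)^\alpha I^\alpha .
\]
By (G), the $n$ quadratic forms $\sigma_j$ have no common zero in $\C^n\setminus\{0\}$, so they are algebraically independent. Hence the functions $\sigma^\alpha$ are linearly independent on $\R^n$, and no nonzero linear functional annihilates all these averages.

(iii) For $W=\la\xi,q\ra^m$ the coefficient is a positive multiple of
\[
P_k(\xi)=\prod_{k_j>0}\ell_j(\xi)^{k_j}\prod_{k_j<0}\bar\ell_j(\xi)^{-k_j}.
\]
Suppose that the values of $P_k$ on $\R^n$ do not span $\C$ over $\R$. Then the polynomials $P_k$ and $P_{-k}$ are proportional. By (G), linear factors with different indices are not proportional, so $a_j$ is proportional to $\bar a_j$ for each $j$. Every normal oscillation is then rectilinear and passes through $q=0$ with nonzero velocity. Thus its energy $\omega_jI_j$ is positive for every $j$, a contradiction.
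\end{proof}

\section{A resonance through the equilibrium}\label{sec3}

\subsection{The directions swept by a torus of zero energy}
The set
\[
\Pi=\{I\in\R^n \mid I_1,\dots,I_n>0,\ \la\omega,I\ra=0\}
\]
is a nonempty open cone in $\omega^\perp$. On the level $H_2=0$ we have $|\dot q|^2=-\la Cq,q\ra$, so there $q$ vanishes only at the equilibrium. Hence, for $I\in\overline\Pi\setminus\{0\}$, we have the map
\[
e_I\colon\T^n\to S^{n-1},\qquad e_I(\theta)=q(I,\theta)/|q(I,\theta)|.
\]

\begin{lem}\label{fib}
\begin{itemize}
\item[(i)] There is $I\in\Pi$ such that $e_I$ is not surjective.
\item[(ii)] Arbitrarily close to any such $I$ there is $I'\in\Pi$ such that $e_{I'}$ has a finite nonempty fiber.
\end{itemize}
\end{lem}

\begin{proof}
(i) For $n=3$ we have $\det C=\prod\omega_j^2>0$. So $C$ has a positive eigenvalue, and the corresponding unit eigenvector is not in the image. For $n\ge4$, take $I\in\overline\Pi$ with only two nonzero components. The image of $e_I$ is then the image of a two-torus, so it is not the whole sphere. The same is true for nearby $I\in\Pi$.

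(ii) Fix a unit vector $g$ outside the image of $e_{I'}$ for all $I'$ near $I$. Let $e$ be a point of the image at which $\la g,e\ra$ is maximal, and put $\xi=g-\la g,e\ra e$. The image is centrally symmetric, so $\xi\ne0$. At every point of the fiber over $e$ we have
\[
\la\xi,q\ra=0,\qquad \la\xi,\partial q/\partial\theta_j\ra=0,\quad j=1,\dots,n.
\]
Let $J=\{j\mid\ell_j(\xi)=0\}$. By (G), it is a proper subset of $\{1,\dots,n\}$. For $j\notin J$ the number $\ell_j(\xi)e^{i\theta_j}$ is real, which leaves two values for $\theta_j$.

Suppose that the fiber is infinite. Then $J\ne\emptyset$. By Proposition \ref{alg}(i), the fiber contains two points with the same $\theta_j$, $j\notin J$, and with different values of $q$. The difference of these values is a nonzero multiple of $e$. Therefore $e$ lies in the real span $L_J$ of the vectors $\operatorname{Re}a_j$, $\operatorname{Im}a_j$, $j\in J$. Since $\xi\perp L_J$, the vector $\xi$ is the orthogonal projection $\xi_J$ of $g$ to $L_J^\perp$. The equation $\la\xi,q\ra=0$ becomes
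\[
\sum_{j\notin J}\pm|\ell_j(\xi_J)|\sqrt{I'_j}=0 ,
\]
with nonzero coefficients that do not depend on $I'$. There are finitely many equations of this form. As $J\neq\emptyset$, the functions $I_j$, $j\notin J$, are independent on $\Pi$. So each equation defines a nowhere dense subset of $\Pi$, and we choose $I'$ outside their union.
\end{proof}

\subsection{The resonant normal form and the cone}

\begin{prop}\label{prep}
After adding an arbitrarily small polynomial to $V$, the following holds. There are a primitive vector $k\in\Z^n$ with $m=\sum|k_j|\ge6$, and smooth canonical coordinates, tangent at the origin to the linear ones, in which $H=N+R$. The function $R$ is flat at the origin. The function $N$ depends on the angles only through $\varphi=\la k,\theta\ra-\varphi_0$, and
\begin{equation}\label{N}
N=h(I)+c\,I^{|k|/2}\cos\varphi+O(|z|^{m+1}),
\end{equation}
where $h=\la\omega,I\ra+\frac12\la TI,I\ra+\dots$ is a polynomial. Moreover, there are $I^0\in\Pi$, an open cone $\K\subset\R^n\setminus\{0\}$ and $b\in(0,1)$ such that:
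\begin{itemize}
\item[(a)] $\la\omega,k\ra=0$ and $\la TI^0,k\ra=0$;
\item[(b)] the form $T$ is nondegenerate on $\omega^\perp$, and $c\la Tk,k\ra>0$;
\item[(c)] the image of the map $q(I^0,\cdot)$ from \eqref{q} meets $\K$, but $q(I^0,\theta)\notin\overline\K$ when $|\varphi|\le b \pmod{2\pi}$.
\end{itemize}
\end{prop}

\begin{proof}
The first variation of $\la\omega,I\ra$ under a quadratic potential is the average of that potential. By Proposition \ref{alg}(ii) and the implicit function theorem, small quadratic potentials realize all small changes of $\omega$. We first make $\omega$ nonresonant. The matrix $T$ of the Birkhoff normal form is then defined for all nearby systems and depends continuously on them. A quartic potential adds its average to $\frac12\la TI,I\ra$. So we can also make any small change of $T$ while keeping $H_2$ fixed.

Choose $I^0$ as in Lemma \ref{fib}(i). Arrange that $T$ is nondegenerate on $\omega^\perp$ and that $\la TI^0,I^0\ra\ne0$. The $T$-orthogonal complement of $I^0$ in $\omega^\perp$ is nondegenerate and has dimension $n-2\ge1$. Thus it contains a vector $\kappa$ with $\la T\kappa,\kappa\ra\ne0$.

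Take a primitive $k$ with nonzero components and $m\ge6$, whose direction is close to that of $\kappa$. We make three further changes, all of which are small when the two directions are close. First we move $\omega$ to a point of $k^\perp$ whose only integer relations are the multiples of $k$. Next, by Lemma \ref{fib}(ii), we move $I^0$ to a point of the new cone $\Pi$ for which $e_{I^0}$ has a finite nonempty fiber $Z=e_{I^0}^{-1}(e_0)$. Finally we correct $T$ so that $\la TI^0,k\ra=0$. The open conditions on $T$ survive.

In the formal Birkhoff normal form, the only terms of degree at most $m$ that depend on the angles are the multiples of $I^{|k|/2}e^{\pm i\la k,\theta\ra}$. By Proposition \ref{alg}(iii), small homogeneous potentials of degree $m$ realize all small changes of their complex coefficient, and they do not affect terms of lower degree. So we may assume that $c\ne0$ and that neither $\varphi_0$ nor $\varphi_0+\pi$ is a value of $\la k,\theta\ra$ on $Z$. Replacing $(c,\varphi_0)$ by $(-c,\varphi_0+\pi)$ if necessary, we obtain (b). The compact set $e_{I^0}(\{\varphi=0\})$ does not contain $e_0$. This gives (c) for a thin cone $\K$ around $e_0$ and small $b$.

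By Borel's lemma, applied to a generating function, the formal normalization is the Taylor series of a smooth canonical transformation. In the new coordinates, let $N$ be the average of $H$ under the subtorus $\{\la k,\theta\ra=0\}$. Then $R=H-N$ is flat.
\end{proof}

From now on $V$ includes this polynomial and $(\theta,I)$ are the new coordinates. The notation $q(I^0,\theta)$ still refers to the linear expression \eqref{q}.

\section{Whiskered tori on the zero energy level}\label{sec4}

We call a quantity depending on $r\to0^+$ \emph{flat} if it is $O(r^M)$ for every $M$, and \emph{moderate} if it is $O(r^{-M})$ for some $M$.

\subsection{Three classical theorems}
We use the following results.

\smallskip
(A) \emph{Normal hyperbolicity} \cite{Fe,HPS,DLS08}. Let a smooth diffeomorphism $f_0$ have a compact normally hyperbolic invariant manifold $\Lambda_0$, along which the derivatives of $f_0^{\pm j}$ grow subexponentially. For every $l$ there are $l'$ and $\delta>0$ with the following property. A map that is $C^{l'}$-close to $f_0$ has a nearby locally invariant manifold $\Lambda$, with local stable and unstable manifolds and strong fibrations of class $C^l$. For two such maps at $C^{l'}$-distance $\eta$, these objects are $O(\eta^\delta)$-close in $C^l$. If the map is exact symplectic and $\Lambda$ is invariant and symplectic, the restricted map is exact symplectic. In that case the stable fibers over a Lagrangian submanifold of $\Lambda$ form a Lagrangian manifold, and so do the unstable fibers.

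\smallskip
(B) \emph{The KAM theorem} \cite{P,La}. Let $f_0(x,y)=(x+\nabla g(y),y)$ on $\T^d\times\{|y|\le1\}$, with $\det g''\ne0$. There are $l$ and $\delta>0$ such that every exact symplectic map at a small $C^l$-distance $\eta$ from $f_0$ has an invariant Lagrangian torus that is $O(\eta^\delta)$-close in $C^2$ to $\T^d\times\{0\}$. On this torus the map is $C^2$-conjugate to a Diophantine translation. The constants depend only on bounds for $g''$, its derivatives and its inverse.

\smallskip
(C) \emph{The inclination lemma} (\cite{FM}, see also \cite{DLS06}). Let $\gamma$ be a torus as in (B), lying in a manifold $\Lambda$ as in (A). If a submanifold $\Gamma$ meets $W^s(\gamma)$ transversally, then $W^u(\gamma)$ lies in the closure of the union of the forward iterates of $\Gamma$.

\subsection{Rescaling and isoenergetic reduction}
By (a) and (b), the vectors $\omega$ and $Tk$ are independent. The implicit function theorem gives a smooth curve $I(r)=r^2(I^0+O(r^2))$ on which $h=0$ and $\la\nabla h,k\ra=0$. Substitute
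\[
I=I(r)+r^{m/2}P,
\]
with $P$ in a large fixed ball. Since $m\ge6$, formula \eqref{N} gives, in every $C^l$-norm,
\begin{equation}\label{scaled}
r^{-m}N=\la\nu_r,P\ra+\tfrac12\la TP,P\ra+c_0\cos\varphi+O(r),
\end{equation}
where $\nu_r=r^{-m/2}\nabla h(I(r))$ is orthogonal to $k$, and $c_0=c\,(I^0)^{|k|/2}$. The function $r^{-m}R$ is flat in every $C^l$-norm. The position of the point $(\theta,P)$ satisfies
\begin{equation}\label{pos}
r^{-1}q=q(I^0,\theta)+O(r),
\end{equation}
again with all derivatives.

Complete $k$ to a basis $k^0,k^1,\dots,k^{n-2},k$ of $\Z^n$ with $\la\omega,k^0\ra>0$. Introduce angles $(\psi,x,\varphi)\in\T\times\T^{n-2}\times\T$ and conjugate variables $(v,y,u)$ by
\[
\psi=\la k^0,\theta\ra,\qquad x_j=\la k^j,\theta\ra,\qquad P=vk^0+\sum_j y_jk^j+uk.
\]
Then $\la\nu_r,P\ra=\nu_r^0v+\la\nu'_r,y\ra$, with $\nu_r^0\asymp r^{-m/2}$. Let $F$ be the Poincar\'e map of the section $\{\psi=0\}$ in the level $\{H=0\}$. The section and the map do not depend on $r$.

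Solve the equation $H=0$ for $v$ and take $s=\psi/\nu_r^0$ as the new time. The variables $(x,\varphi,y,u)$ then obey Hamilton's equations with the Hamiltonian
\begin{equation}\label{red}
-\nu_r^0v=\la\nu'_r,y\ra+E_r(y,u,\varphi)+R_r(x,\varphi,y,u,s).
\end{equation}
The first two terms are obtained from the equation $N=0$, and $R_r$ is flat. As $r\to0$, the function $E_r$ converges with all derivatives to the restriction of $\frac12\la TP,P\ra+c_0\cos\varphi$ to $P\in\omega^\perp$. Completing the square, we write this limit as
\[
E_0=\frac\alpha2\big(u+\la\beta,y\ra\big)^2+c_0\cos\varphi+\frac12\la Sy,y\ra,\qquad\alpha=\la Tk,k\ra.
\]
By (b), $\alpha c_0>0$ and $\det S\ne0$.

Thus, for small $r$ and fixed $|y|\le2$, the function $E_r$ describes a pendulum. It has a saddle near $\varphi=0$ and a separatrix loop along which $\varphi$ increases by $2\pi$. Let $\Sigma_r\subset\{N=0\}$ be the $n$-dimensional manifold given by this loop at $y=0$, with $\psi$ and $x$ arbitrary. It is a Lagrangian graph over the angles and depends continuously on $r$.

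\begin{prop}\label{tori}
For every small $r$, some iterate $f_r$ of $F$ has an invariant torus $\gamma_r\cong\T^{n-2}$ as in {\rm(C)}. Follow $W^u(\gamma_r)$ along the loop up to $\varphi=2\pi-b/4$, and follow $W^s(\gamma_r)$ back along the loop to $\varphi=b/4$. Both are Lagrangian graphs over $(x,\varphi)$. In the coordinates $(x,\varphi,y,u)$, their $C^1$-distance from $\Sigma_r\cap\{\psi=0\}$ is bounded by a flat function $\eta(r)$.
\end{prop}

\begin{proof}
Let $f_r=F^j$, where $j$ is the integer part of $\nu_r^0/2\pi$. This is the map of the system \eqref{red} over a time that tends to $1$. Multiply $R_r$ by a cut-off function of $y$ that equals $1$ for $|y|\le1$ and $0$ for $|y|\ge3/2$. This makes the region $|y|\le2$ invariant and changes nothing near $y=0$.

The term $\la\nu_r',y\ra$ commutes with $E_r$ and generates translations in $x$. Hence, up to a translation, $f_r$ converges with all derivatives to the time-one map of $E_0$. The latter has the normally hyperbolic symplectic cylinder $\{\varphi=0,\ u=-\la\beta,y\ra\}$, on which it acts as a shear. The translations form a compact group, so (A) and (B) apply with constants independent of $r$.

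Let $f_r^0$ be the same map with $R_r=0$. On its invariant cylinder it is an integrable map whose twist tends to $S$. The difference $f_r-f_r^0$ is flat. By (A), the cylinders of the two maps and their fibrations are at flat distance in any fixed $C^l$-norm. So are the induced symplectic forms. By Moser's deformation argument, the restriction of $f_r$ to its cylinder is, in canonical coordinates, a flat exact symplectic perturbation of the integrable twist map.

Now (B) gives $\gamma_r$, at flat distance from the torus $y=0$. By (A), its local stable and unstable manifolds are Lagrangian and at flat $C^1$-distance from those of that torus. A bounded number of iterations extends the estimate along the loop.
\end{proof}

\begin{rem}\label{private}
By \eqref{pos} and (c), for small $r$ the points with $|\varphi|\le b$ project outside $\K$. So a perturbation of the potential that vanishes outside $\K$ does not change the flow near any $\gamma_r$. It also preserves the part $\varphi\le b$ of $W^u(\gamma_r)$ and the part $\varphi\ge2\pi-b$ of $W^s(\gamma_r)$.
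\end{rem}

\section{Heteroclinic connections and instability}\label{sec5}

\subsection{Bumps along a ray}
The map $q(I^0,\cdot)$ has finite fibers, so it has rank $n$ on a dense set. By (c) and Sard's theorem, $e_{I^0}$ has a regular value $e\in\K$ with a nonempty fiber. This fiber is a finite union of analytic circles in the region $b<\varphi<2\pi-b$. On each circle $|q|$ is nonconstant, by Proposition \ref{alg}(i). Hence there is an integer $\mu$ such that, at every point of the fiber, some derivative of $|q|$ along the fiber, of order between $1$ and $\mu$, is nonzero.

Choose a point $\theta^*$ of the fiber at which the first derivative is nonzero, and put $q^*=q(I^0,\theta^*)$. The map $q(I^0,\cdot)$ is a local diffeomorphism at $\theta^*$. By \eqref{pos}, there is $\tau\in(0,1)$ such that, for small $r$, the projection of $\Sigma_r$ to $Q$ contains the segment $\{trq^*\mid\tau\le t\le1\}$. Set
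\[
r_i=\tau^i,\qquad d=1+\mu m,
\]
and let $B_i$ be the ball of radius $r_i^d$ centered at $r_iq^*$. For large $i$ these balls are disjoint and lie in $\K$.

\begin{lem}\label{spots}
For small $r$, the projection of $\Sigma_r$ contains the center of some $B_i$. The part of $\Sigma_r$ lying over $\bigcup B_i$ is covered, in the coordinates $\theta$, by a bounded number of balls of radius $O(r^m)$.
\end{lem}

\begin{proof}
For the first claim, choose $i$ with $\tau\le r_i/r\le1$.

On $\Sigma_r$ we have $|q|\asymp r$. So only a bounded number of the $B_i$ are met, all with $r_i\asymp r$. By \eqref{pos}, the points of $\Sigma_r$ with $q/|q|=e$ form a regular curve that converges smoothly to the fiber above. A point lying over $B_i$ is within $O(r^{d-1})$ of a point of this curve at which
\[
|q|/r=r_i|q^*|/r+O(r^{d-1}).
\]
Divide the curve into a fixed number of arcs, on each of which one derivative of $|q|/r$, of some order $1\le j\le\mu$, is bounded away from zero. On such an arc, the set where $|q|/r$ is within $\delta$ of a given constant consists of at most $j$ intervals of length $O(\delta^{1/j})$. Since $(d-1)/\mu=m$, the claim follows.
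\end{proof}

The heights of the bumps must dominate $\eta$ and vary slowly. Choose nondecreasing integers $n_i\to\infty$ with $n_i\le i$ and $n_{i+1}\le n_i+1$, growing so slowly that
\[
\sup_{r\le r_i}\eta(r)\le r_i^{2n_i}\qquad\text{for large } i.
\]
Put $\eps_i=r_i^{n_i}$, and $\eps(r)=\eps_i$ for $r_{i+1}<r\le r_i$. Then $\eps$ is flat and $\eta\le\eps^2$ for small $r$. Since $1\le\eps_i/\eps_{i+1}\le\tau^{-2i-1}$, the ratio $\eps(r')/\eps(r)$ is moderate whenever $r'\asymp r$.

Let $w\ge0$ be a smooth function supported in the unit ball, with $w(q)=1$ for $|q|\le1/2$. Define
\begin{equation}\label{W0}
W_0(q)=\sum_{i\ge i_0}\eps_i\,w\Big(\frac{q-r_iq^*}{r_i^d}\Big).
\end{equation}
This function is smooth, is flat at the origin and vanishes outside $\K$. It tends to zero in $C^\infty$ as $i_0\to\infty$. We fix a large $i_0$.

\subsection{Existence of connections}
A smooth function $U$ is called a \emph{correction} if it vanishes outside $\K$ and its derivatives of order at most $3$ at $q$ are bounded by $\eps(|q|)^2$. Let
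\[
D=\{(x,\varphi)\mid 2\pi-b\le\varphi\le2\pi-b/2\}.
\]
In the unscaled actions, $\Sigma_r\cap\{\psi=0\}$ is the graph of a closed one-form $\varsigma_r$ on $D$.

\begin{prop}\label{het}
There is $\rho_0>0$ with the following property. Assume that
\begin{equation}\label{close}
r\le r'\le\min(2r,\rho_0),\qquad \sup_D|\varsigma_r-\varsigma_{r'}|\le\eps(r)^2.
\end{equation}
Then, for every correction $U$, the system with the potential $V+W_0+U$ has a trajectory through $W^u(\gamma_r)\cap W^s(\gamma_{r'})$ whose projection to $Q$ meets $\K$.
\end{prop}

\begin{proof}
We write $\eps=\eps(r)$, and $O^*(a)$ for a quantity bounded by $a$ times a moderate factor that does not depend on $U$ or $r'$.

\emph{The stable manifold.} By Remark \ref{private}, Proposition \ref{tori} and \eqref{close}, $W^s(\gamma_{r'})$ contains the graph of a closed form
\begin{equation}\label{st}
\varsigma^s=\varsigma_r+O^*(\eps^2)\qquad\text{on } D.
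\end{equation}

\emph{The unstable manifold.} For $X\in D$, follow the trajectory of $N$ on $\Sigma_r$ backwards from $X$ until $\varphi=b$, and set
\[
M(X)=\int W_0(q(t))\,dt\ge0,
\]
where the integral is taken over this segment.

A fixed number of iterates of $f_r$ carries a piece of $W^u(\gamma_r)$ lying in $|\varphi|<b$ to a graph over a neighborhood of $D$. The initial piece is not affected by $W_0+U$. The reduced Hamiltonian of $H+W_0+U$, defined as in \eqref{red}, differs from that of $N$ by $O^*(\eps)$ in $C^3$. The derivatives of order at least two of the latter are bounded, and so is the interval of the time $s$.

By Gronwall's inequality and Taylor's formula, the perturbed image of the piece is again a Lagrangian graph over $D$. Up to $O^*(\eps^2)$, it is given by the first variation of $\Sigma_r$ under $W_0$. Indeed, the contributions of $R$, of $U$ and of the initial deviation from $\Sigma_r$ are all $O^*(\eps^2)$.

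By the Hamilton--Jacobi equation at zero energy, the first variation of a generating function of $\Sigma_r$ has time derivative $-W_0$ along the trajectories. Thus $W^u(\gamma_r)$ contains the graph of a closed form
\begin{equation}\label{un}
\varsigma^u=\varsigma_r-dM+O^*(\eps^2)\qquad\text{on } D.
\end{equation}

\emph{The function $M$.} On $\Sigma_r$ the angular velocities are constants plus $r^{m/2}$ times functions of $\varphi$ with bounded derivatives. Moreover, $\dot\psi\to\la\omega,k^0\ra>0$. The passage from $\varphi=b$ to $\varphi=2\pi-b/4$ takes time $O(r^{-m/2})$. During this time the flow maps on $\Sigma_r$ are uniformly Lipschitz, and a trajectory crosses $\{\psi=0\}$ at most $O(r^{-m/2})$ times, uniformly transversally. By Lemma \ref{spots}, the support of $M$ is covered by $O(r^{-m/2})$ balls of radius $O(r^m)$. The sum of their diameters tends to zero.

By the same lemma, some trajectory on $\Sigma_r$ passes over the center of a ball $B_i$ with $r_i\asymp r$. Its speed in $Q$ is less than $1$. It crosses the section at a point $X^*\in D$ with $\varphi=2\pi-3b/4+o(1)$, and
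\begin{equation}\label{peak}
M(X^*)\ge\eps_ir_i^d .
\end{equation}
The radii of the spheres around $X^*$ that meet the support of $M$ form a set whose measure tends to zero. So there is a closed Euclidean ball $\mathcal B\subset D$ centered at $X^*$, of radius less than $b/8$, such that $M=0$ on $\partial\mathcal B$.

\emph{Conclusion.} By \eqref{st} and \eqref{un}, on $\mathcal B$ we have $\varsigma^s-\varsigma^u=d\Phi$, with $\Phi=M+O^*(\eps^2)$. Since $\eps$ is flat and $\eps/\eps_i$ is moderate, for small $r$ the error is less than one third of the right-hand side of \eqref{peak}. Therefore $\Phi$ attains its maximum at an interior point $X$ of $\mathcal B$, and $M(X)>0$. The two graphs intersect over $X$.

The trajectory of $N$ through $X$ passes over some $B_j$, whose distance from $\partial\K$ is of order $r$. Along this segment the heteroclinic trajectory is at flat distance from it, so its projection meets $\K$.
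\end{proof}

\subsection{Transversality}
The next lemma uses a perturbation that is familiar from theorems of Kupka--Smale type for potentials.

\begin{lem}\label{trans}
For a trajectory given by Proposition \ref{het} there is $Y\in C^\infty$, with compact support in $\K$, such that after adding $\delta Y$ to the potential the same trajectory is a transversal intersection of $W^u(\gamma_r)$ and $W^s(\gamma_{r'})$, for all small $\delta>0$.
\end{lem}

\begin{proof}
The projection $q(t)$ can lie in $\K$ only during a compact interval of time. In this interval $\dot q$ has finitely many zeros, because the trajectory is not an equilibrium. Take a point of the curve in $\K$ that is not a turning point. Near it the curve is a finite union of embedded arcs $A_1,\dots,A_l$. The boundaries in $A_1$ of the closed sets $A_1\cap A_j$ are nowhere dense. Near a point of $A_1$ outside these boundaries, the whole curve coincides with $A_1$. Let $Y$ be the squared distance to $A_1$, multiplied by a nonnegative bump function centered at this point.

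Both $Y$ and $dY$ vanish along the curve, so the trajectory survives. Compare the two invariant manifolds at its point over $D$. The stable manifold is unchanged there. The tangent spaces of the unstable manifold form a path $L_\delta$ of Lagrangian subspaces. By the variational equations, the derivative of this path at $\delta=0$ is, up to sign, the quadratic form
\[
\zeta\longmapsto\int Y''(q(t))\big(\zeta(t),\zeta(t)\big)\,dt\ \ge0 .
\]
Here $\zeta(t)$ is the variation of $q(t)$ determined by a vector of $L_0$.

If this form vanishes on $\zeta$, then $\zeta=a(t)\dot q$ on some interval of time. The corresponding variation of the energy is $\dot a\,|\dot q|^2_{\mathbf G}$, and it must be zero. So $a$ is constant. The variation is then a shift of time, which corresponds to the zero vector of the section.

Hence the form is definite. A Lagrangian path with a definite derivative at $\delta=0$ is transversal to any fixed Lagrangian subspace for all small $\delta\ne0$ (see \cite{RS}).
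\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{ell}]
Ellipticity implies $\det C\ne0$, so $C$ has a negative eigenvalue. We apply Lemma \ref{gen} and Proposition \ref{prep}, and add the potential \eqref{W0}.

The form $\varsigma_r$ is continuous in $r$, and $\eps(r)$ is bounded away from zero on compact subsets of $(0,\rho_0]$. So there is a sequence $\rho_0>\rho_1>\rho_2>\dots$ tending to zero such that every pair $(r,r')=(\rho_{l+1},\rho_l)$ satisfies \eqref{close}. Write $\gamma^l=\gamma_{\rho_l}$.

We choose functions $U_1,U_2,\dots$ with compact supports in $\K$ by induction. Proposition \ref{het}, applied to the correction $U_1+\dots+U_{l-1}$, gives an intersection of $W^u(\gamma^{l+1})$ and $W^s(\gamma^l)$. By Lemma \ref{trans}, an arbitrarily small $U_l$ makes it transversal. A transversal intersection persists under all sufficiently $C^2$-small perturbations that vanish outside $\K$.

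Choose the $U_l$ to decrease fast enough. Then all partial sums are corrections, and $U=\sum U_l$ is smooth, flat at the origin and as small as we wish. For the potential $V+W_0+U$, the manifolds $W^u(\gamma^{l+1})$ and $W^s(\gamma^l)$ have a transversal intersection for every $l\ge1$.

Let $\mathcal W_l$ be the union of the trajectories through $W^u(\gamma^l)$. By (C),
\[
\mathcal W_l\subset\overline{\mathcal W_{l+1}} .
\]
Take a small open ball $O_1$ in the zero energy level that meets $\mathcal W_1$ and whose closure does not contain the equilibrium. If an open ball $O_l$ meets $\mathcal W_l$, then it contains a point of $\mathcal W_{l+1}$. At some time $t_l<-l$, the trajectory of this point is within $O(\rho_{l+1})$ of the equilibrium. The same holds for all points of the closure of a small ball $O_{l+1}$ around it, with $\overline{O_{l+1}}\subset O_l$.

The trajectory $z(t)$ of a point of $\bigcap\overline{O_l}$ is nonconstant, and $z(t_l)\to0$. The points $z(t_l)$ approach the equilibrium, while their forward trajectories all pass through $z(0)$. So the equilibrium is unstable.
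\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A nondegenerate minimum persists under small admissible perturbations, and the energy is then a Lyapunov function.

Suppose that $C$ is not positive definite. By Lemma \ref{gen}, after adding an arbitrarily small quadratic potential, $C$ has a negative eigenvalue and (G) holds. If some eigenvalue of \eqref{lin} is not purely imaginary, then one has a positive real part and the equilibrium is unstable. Otherwise the equilibrium is elliptic, and Theorem \ref{ell} applies.
\end{proof}

\begin{rem}
The instability need not be visible in the Taylor series. If $T$ is definite on $\omega^\perp$, then $\la\omega,I\ra^4+(N-\la\omega,I\ra)^2$ is a formal first integral of the perturbed system with a positive definite leading term. In this case the equilibrium is formally stable and Lyapunov unstable.
\end{rem}

\section{Steady motions and gyroscopic Chaplygin systems}\label{sec6}

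\subsection{Steady motions and libration points}
Consider a natural system with cyclic coordinates. At fixed values of the cyclic momenta, Routh's reduction gives a system of the form \eqref{H} with the amended potential (see \cite{AKN}). A perturbation of the original potential that does not depend on the cyclic coordinates is simply added to the amended potential. Therefore, with at least three positional coordinates, a steady motion is robustly stable in the reduced system exactly when it is a nondegenerate minimum of the amended potential. This is a converse of Routh's theorem.

The spatial circular restricted three-body problem has the form \eqref{H} in the rotating frame, with $n=3$. For mass ratios below Routh's critical value, the triangular libration points are elliptic and the effective potential has index two there. By Theorem \ref{ell}, they become unstable after an arbitrarily small smooth change of the potential. The theorem does not decide the stability for the unperturbed Newtonian potential.

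\subsection{Nonholonomic systems with a Chaplygin multiplier}
Dragovi\'c, Gaji\'c and Jovanovi\'c \cite{DGJ} studied Chaplygin systems with gyroscopic forces. The reduced system lives on a manifold $\mathcal S$ with a metric $\mathbf g$, a two-form $\mathbf f$ and a potential, and it contains an additional term coming from the curvature of the constraints.

Suppose that it has a Chaplygin multiplier $\mathcal N>0$ and that $\mathcal N\mathbf f$ is closed. By \cite[Theorem 5.1]{DGJ}, this condition does not involve the potential. The substitution $dt'=\mathcal N\,dt$ turns the reduced system into \eqref{H} with $\mathbf G=\mathcal N^2\mathbf g$, $\mathbf F=\mathcal N\mathbf f$ and the same potential. Lyapunov stability does not depend on the parametrization of the trajectories, so we obtain the following statement.

\begin{cor}
Let a reduced gyroscopic Chaplygin system with $\dim\mathcal S\ge3$ have a Chaplygin multiplier $\mathcal N$ such that $\mathcal N\mathbf f$ is closed. An equilibrium of this system is robustly stable if and only if it is a nondegenerate minimum of the reduced potential.
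\end{cor}

\end{document}
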